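\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\HH{\mathbb H}
\def\e{\mathbf e}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\adj{\operatorname{adj}}
\def\diag{\operatorname{diag}}
\def\ord{\operatorname{ord}}
\def\sgn{\operatorname{sgn}}
\allowdisplaybreaks

\begin{document}

\title{Oscillatory solitons of $U(1)$-invariant mKdV equations: resolution and collision shifts for all finite-energy solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every solution of the Hirota equation or the Sasa-Satsuma equation with initial data in $H^1(\R)$ is shown to converge, uniformly in space as $t\to\pm\infty$, to a superposition of solitons and bound states of solitons. No weighted decay, smallness or spectral genericity is assumed. There may be infinitely many eigenvalues, with any multiplicities and with coinciding speeds, and arbitrary spectral singularities. The asymptotic waves move on straight or logarithmically curved paths. Formulas are derived for their shifts in position, phase and polarization, including the shifts caused by radiation. These formulas determine the asymptotic waves completely, except for at most two bounded parameters in a wave whose speed is the group velocity of a point mass of the radiation. A solution decays uniformly if and only if it has no eigenvalues. The same results hold for the vector mKdV equation and the focusing nonlinear Schr\"odinger equation.
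\end{abstract}

\maketitle

\section{Introduction}

Among the complex modified Korteweg-de Vries (mKdV) equations with a $U(1)$ phase symmetry, two are integrable. After scaling, they are the Hirota equation \cite{Hir}
\begin{equation}\label{heq}
u_t+24|u|^2u_x+u_{xxx}=0
\end{equation}
and the Sasa-Satsuma equation \cite{SS}
\begin{equation}\label{sseq}
u_t+6(u\bar u_x+3u_x\bar u)u+u_{xxx}=0 .
\end{equation}
Each has a family of oscillatory solitons
\begin{equation}\label{oscil}
u=e^{i\varphi}e^{i(\kappa\xi+\nu t)}U(\xi-x_0),\qquad \xi=x-ct,
\end{equation}
labelled by a complex number $\zeta=\kappa+ik$ with $k>0$. The speed is $c=k^2-3\kappa^2$, which can have either sign, and the frequency is $\nu=-2\kappa(k^2+\kappa^2)$. We call $x_0$ the position and $\varphi$ the envelope phase.

Anco, Mia and Willoughby \cite{AMW} analyzed the explicit $2$-soliton solutions with $c_1\neq c_2$. They showed that these split into two waves \eqref{oscil} as $t\to\pm\infty$, computed the shifts of $x_0$ and $\varphi$, and found that the position shifts obey $k_1\Delta x_1+k_2\Delta x_2=0$.

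A general solution is more complicated in four ways:
(1) it carries radiation, which travels alongside the left-moving and standing solitons;
(2) it can contain infinitely many solitons;
(3) its eigenvalues can be multiple and can share a speed;
(4) its transmission coefficient can be singular on the real axis.
All four occur without any control in the energy space $H^1(\R)$.

In the present paper we prove that, for every $u(0,\cdot)\in H^1(\R)$,
\begin{equation}
\lim_{t\to\pm\infty}\ \sup_{x\in\R}\Big|u(t,x)-\sum_\alpha u_\alpha^\pm(t,x)\Big|=0 .
\end{equation}
Here each $u_\alpha^\pm$ is a soliton, or a bound state of solitons, moving on a path $x=c_\alpha t+\sigma_\alpha\ln|t|$, and the series converges uniformly. We also compute the shifts of these waves.

In section~\ref{data}, we construct scattering data for finite-energy solutions and describe the bound states. The key point is that the Jost solutions are analytic contractions in the spectral parameter, uniformly in $t$ and $x$.

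In section~\ref{asymptotics}, we determine all large-time limits of the Jost solutions in moving coordinates. This uses a harmonic measure estimate, a Wronskian identity, and Pad\'e approximation of the exponential. No Riemann-Hilbert problem is deformed. The outcome is the resolution theorem, Theorem~\ref{thm:res}, which is the main result.

In section~\ref{com}, we show how the conserved momentum is distributed over the rays $x=vt$.

In section~\ref{shifts}, we derive the shifts for both equations, recover the formulas of \cite{AMW}, and find the correction that radiation makes to the relation $\sum k_j\Delta x_j=0$.

In section~\ref{remarks}, we point out some features of the interactions, extend the results to the nonlinear Schr\"odinger (NLS) equation, and state what is left open.

Previous work on soliton resolution for this family of equations uses nonlinear steepest descent. It covers the focusing NLS equation \cite{BJM}, the real mKdV equation \cite{CL}, the Hirota equation \cite{YTL}, the Sasa-Satsuma equation \cite{XF} and, most recently, the coupled NLS equations \cite{HLS}. These results give decay rates and the leading radiation term, which we do not. They require data in a weighted space, finitely many eigenvalues and no spectral singularities, and the last two conditions can fail even for Schwartz data \cite{Zho}. For the NLS equation, multiple eigenvalues are allowed in \cite{WCF}, and special cases with spectral singularities or infinitely many solitons are treated in \cite{Kam1,Kam2}. For unweighted data, multi-solitons of the NLS and complex mKdV equations are orbitally stable \cite{KT2}, and large-time descriptions are now available for the defocusing NLS equation \cite{Che} and the Benjamin-Ono equation \cite{GG,PT}. We know of no earlier resolution theorem for all data in an unweighted space for any of the focusing equations considered here.

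Several ingredients are classical in more restricted settings. Pair shifts go back to \cite{ZS1}, polarization shifts to \cite{Man,Tsu}, and shifts caused by radiation appear in \cite{Alo,BJM}. Logarithmic paths of pure multiple-pole solitons were found in \cite{Olm,Sch,ZL}, and infinite superpositions of solitons were constructed in \cite{GKZ}. The plan of proving that all limit points are reflectionless is modelled on Remling's theorem for spatial shifts of Jacobi matrices \cite{Rem}. Normal families of Jost solutions are also used in \cite{Che}.

Hereafter we treat both equations at once through the vector mKdV equation
\begin{equation}\label{veq}
q_t+3\big(|q|^2q_x+(q^*q_x)q\big)+q_{xxx}=0,\qquad q(t,x)\in\C^N,
\end{equation}
where $*$ is the Hermitian conjugate. Equation \eqref{heq} is the case $q=2u$, and equation \eqref{sseq} is the case $q=\sqrt2\,(u,\bar u)^T$.

\section{Scattering data and soliton solutions}\label{data}

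The local Cauchy theory of \cite{KPV} is a contraction argument that applies to any cubic nonlinearity with one derivative, and so to \eqref{veq} (see also \cite{Sta}). The integrals of $|q|^2$ and $|q_x|^2-|q|^4$ are conserved. Hence each datum in $H^1$ generates a global solution $q\in C(\R;H^1)$ with $\sup_t\|q(t)\|_{H^1}<\infty$. On bounded time intervals this solution is an $H^1$ limit of smooth solutions, meaning solutions in $C^1(\R;H^m)$ for all $m$. We call $q$ a \emph{finite-energy solution}, and we use no other facts from the Cauchy theory.

Equation \eqref{veq} is the compatibility condition for
\begin{equation}\label{lax}
\Psi_x=(Q-i\zeta\Pi)\Psi,\qquad \Psi_t=V\Psi,
\end{equation}
where
\begin{gather*}
\Pi=\diag(1,0_N),\qquad \Sigma=2\Pi-I,\qquad Q=\begin{pmatrix}0&-q^*\\ q&0\end{pmatrix},\\
V=-i\zeta^3\Pi+\zeta^2Q+i\zeta\Sigma(Q_x-Q^2)-Q_{xx}+2Q^3+[Q_x,Q].
\end{gather*}
Both coefficient matrices in \eqref{lax} are anti-Hermitian for real $\zeta$. We write $\zeta=\kappa+ik$, denote the upper half-plane by $\HH$, and put
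\begin{equation}
\theta=\zeta x+\zeta^3t,\qquad c(\zeta)=k^2-3\kappa^2,\qquad\text{so that}\quad \Im\theta=k(x-c(\zeta)t).
\end{equation}
For real $s$, the number $c(s)=-3s^2$ is the group velocity of linear waves.

\subsection{Schur functions}

A \emph{Schur function} is a scalar, vector or matrix function that is analytic in $\HH$ with operator norm at most $1$. It is \emph{primitive} if its entries have no common non-constant inner factor. We need five facts. The background is in \cite[Ch.~II]{Gar} and \cite[Ch.~V]{SNF}.

\smallskip
(F1) A scalar Schur function $f\not\equiv0$ is determined, up to a unimodular constant, by its zeros, a factor $e^{i\tau\zeta}$ with $\tau\ge0$, and its boundary measure $\rho_f$. This measure is the vague limit of $-\ln|f(s+i\eta)|\,ds$ as $\eta\downarrow0$. Enlarging any of these data decreases $|f|$.

Let $g\not\equiv 0$ be another scalar Schur function and let $O$ be relatively open in $\overline\HH$. Suppose $f/g$ is analytic in $O\cap\HH$ and $\limsup|f/g|\le1$ at each real point of $O$. Then, within $O$, the zeros and boundary measure of $f$ dominate those of $g$. For vector $f$ we apply this to $\e^*f$ for each unit vector $\e$.

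\smallskip
(F2) Suppose $f$ is primitive, $Z$ is meromorphic, and $f_iZ$ is bounded for every entry $f_i$ of $f$. Then $Z$ is in the Smirnov class, because its inner denominator divides every $f_i$. So $Z$ is Schur if its boundary values have norm at most $1$.

\smallskip
(F3) An $M\times n$ Schur function of rank $n$ can be written as $\Phi D$, where $D$ is an $n\times n$ Schur function, $\Phi$ is Schur with isometric boundary values, and the vector of $n\times n$ minors of $\Phi$ is primitive.

To see this, take the inner-outer factorization $\Phi_1D_1$, with Hardy spaces transplanted from the disc. By the Beurling-Lax theorem, the rows $f\Phi_1$ with $f\in H^2$ are dense in $H^2B$ for some $n\times n$ inner function $B$. Then $\Phi_1=\Phi B$, and we put $D=BD_1$. There are bounded $F_m$ with $F_m\Phi\to I$ in $H^2$. By the Cauchy-Binet formula, a common inner factor of the minors divides $\det(F_m\Phi)$. This tends to $1$ in $H^{2/n}$, so the factor is constant.

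\smallskip
(F4) Let $F$ be a square Schur function with $1-|\det F(iy)|^2\le4K/y$ for all $y>0$. The Schwarz-Pick inequality gives
\[
\|F'(iy)\|\le(2y)^{-1}\|I-FF^*\|^{1/2}\|I-F^*F\|^{1/2}\le2K/y^2 .
\]
Hence $F(iy)$ has a unitary limit $F(i\infty)$, and $\|F(iy)-F(i\infty)\|\le2K/y$. If $K=0$, then $F$ is constant.

\smallskip
(F5) Let $\Delta\subset\HH$ be a half-disc with its diameter on $\R$, let $\Delta'$ be the concentric half-disc of half the radius, and fix $\zeta_*\in\Delta$. Let $F$ be a matrix function that is analytic in $\HH$ and bounded in $\Delta$, with $\limsup\|F\|\le1$ on the diameter. Suppose $|f|\,\|F\|\le M$ in $\Delta$, where $f$ is a scalar Schur function and $M\ge1$. Then
\begin{equation}\label{halfdisc}
\ln\|F(\zeta)\|\le C\,\Im\zeta\,\ln(M/|f(\zeta_*)|),\qquad \zeta\in\Delta',
\end{equation}
where $C$ depends only on $\Delta$ and $\zeta_*$.

Indeed, for radius $r$ and center $0$, the harmonic measure $\omega_\zeta$ has density
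\[
\frac{2(r^2-|\zeta|^2)\Im\zeta\,\Im w}{\pi r|w-\zeta|^2|w-\bar\zeta|^2}
\]
at a point $w$ of the arc. So $\omega_\zeta\le C\Im\zeta\;\omega_{\zeta_*}$ on the arc when $\zeta\in\Delta'$. Since $\ln\|F\|$ is subharmonic, it is at most $\int_{\rm arc}\ln(M/|f|)\,d\omega_\zeta$. Since $\ln(M/|f|)$ is non-negative and superharmonic, its integral over the arc against $\omega_{\zeta_*}$ is at most its value at $\zeta_*$.

\subsection{Jost solutions}

Fix $t$ and $\zeta\in\HH$. Define a column $p$ and an $(N+1)\times N$ matrix $W$, each with an upper block of one row and a lower block of $N$ rows, by
\begin{equation}\label{volterra}
\begin{aligned}
p_1(x)&=1-\int_{-\infty}^xq^*p_2\,dz,& p_2(x)&=\int_{-\infty}^xe^{i\zeta(x-z)}q\,p_1\,dz,\\
W_1(x)&=\int_x^\infty e^{i\zeta(z-x)}q^*W_2\,dz,& W_2(x)&=I-\int_x^\infty q\,W_1\,dz .
\end{aligned}
\end{equation}
Eliminating $p_2$ and $W_1$ gives Volterra equations. Their kernels are dominated by a function with $L^1$ norm at most $\|q\|_{L^2}^2/k$. So there are unique bounded solutions, which are analytic in $\zeta$ and depend smoothly on $q\in L^2$. Both $e^{-i\zeta x}p$ and $W$ solve the first equation in \eqref{lax}.

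The matrix $P=(p,W)$ has $x$-independent determinant $a(\zeta)$, and
\begin{equation}\label{ends}
P\to\diag(1,A)\quad(x\to-\infty),\qquad P\to\diag(a,I)\quad(x\to+\infty),
\end{equation}
where $A(\zeta)$ is an $N\times N$ matrix with $\det A=a$. Let $\tilde p$ be the first row of the adjugate $\adj P$, and let $\tilde W$ consist of the other rows. The entries of $\tilde p$ are the signed $N\times N$ minors of $W$. By uniqueness for linear differential equations, $p$ never vanishes and $W$ has rank $N$ everywhere. Also $\tilde W_x=-\tilde W(Q-i\zeta\Pi)$.

For any constant vector $\e$,
\[
\partial_x|p|^2=-2k|p_2|^2,\qquad \partial_x|W\e|^2=2k|W_1\e|^2,\qquad \partial_x|\e^*\tilde W|^2=-2k|\e^*\tilde W\Pi|^2 .
\]
Together with \eqref{ends}, this shows that $p$, $W$, $\tilde p$, $\tilde W$, $A$, $a$ are Schur functions, and that
\begin{equation}\label{mono}
|A\e|\le|W\e|,\qquad \|\tilde W\|\le\|\adj A\|,\qquad e^{-k|z|}\le\frac{|p(x+z)|}{|p(x)|}\le e^{k|z|}.
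\end{equation}

Now put $\zeta=iy$ with $y\ge1$. From \eqref{volterra} we get $|p_1-1|\le\|q\|_{L^2}^2/y$. Moreover, $yp_2$ is the convolution of $qp_1$ with an approximate identity of width $1/y$. Hence
\begin{equation}\label{large}
\|P-I\|\le\frac Cy,\qquad |yp_2-q|\le\frac C{\sqrt y},\qquad \Big|y(1-p_1)-\int_{-\infty}^x|q|^2\,dz\Big|\le\frac Cy ,
\end{equation}
where $C$ depends only on $\sup_t\|q\|_{H^1}$.

Next we consider the time dependence. For a smooth solution, $p_t-(V+i\zeta^3)p$ and $W_t-VW$ are bounded solutions of the same $x$-equations as $p$ and $W$. They tend to zero at $-\infty$ and $+\infty$ respectively, so they vanish. Thus $P\diag(e^{-i\theta},I)$ solves both equations \eqref{lax}, and letting $x\to-\infty$ gives $A_t=0$.

Take a base point $(t_0,x_0)$, mark values there by a subscript $0$, and put $\vartheta=\theta-\theta_0$. The transition matrix $G$ of \eqref{lax} from $(t_0,x_0)$ to $(t,x)$ is entire in $\zeta$ and unitary for real $\zeta$. It satisfies
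\begin{equation}\label{G}
P\diag(e^{-i\vartheta},I)=GP_0,\qquad\text{that is,}\qquad aG=e^{-i\vartheta}p\,\tilde p_0+W\tilde W_0 .
\end{equation}

For a finite-energy solution we define $G$ by \eqref{G}. The matrices $G$ of smooth approximations converge locally uniformly off the zeros of $a$, and hence on all of $\HH$ by the maximum principle. On any half-disc $\Delta$ they satisfy (F5), with $f$ their own coefficient $a$ and $M=1+\sup_\Delta|e^{-i\vartheta}|$. If we choose $\zeta_*$ with $a(\zeta_*)\ne0$, the bound \eqref{halfdisc} passes to the limit. Exchanging the two points gives the same bound for $G^{-1}$.

Finally, suppose an inner function $S$ divides $p(x_0)$. It has no exponential factor, by \eqref{large}. Then \eqref{G} and (F1), with $O=\overline\HH$, give $|p(x)|\le|S|$ for all $x$. Letting $x\to-\infty$ shows that $S$ is constant. The same argument with $G^{-1}$ and $x\to+\infty$ applies to $\tilde p$. From $p\tilde p=aI-W\tilde W$ and \eqref{mono} we get $|p||\tilde p|\le2\|\adj A\|$, so an inner factor of $\adj A$ would divide $p\tilde p$. We have proved the following.

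\begin{prop}\label{prop:jost}
For a finite-energy solution, $A$ and $a$ are independent of $t$. The matrices $G^{\pm1}$ are analytic in $\HH$, bounded on bounded sets, and satisfy $\limsup\|G^{\pm1}\|\le1$ at every real point. The functions $p$, $\tilde p$ and $\adj A$ are primitive.
\end{prop}

\subsection{Eigenvalues and radiation}

The \emph{eigenvalues} are the distinct zeros $\zeta_j=\kappa_j+ik_j$ of $a$ in $\HH$. Let $m_j$ be their multiplicities and $c_j=c(\zeta_j)$ their speeds. The \emph{radiation measure} is $\rho=\rho_a$. Its absolutely continuous part is $-\ln|a(s)|\,ds$, and we allow it to have a singular part. (Singular factors arise as limits of multiple-pole solitons, in the regime of \cite{BLM}.)

Since $|1-a(iy)|\le\|q\|_{L^2}^2/y$, Fatou's lemma shows that $a$ has no exponential factor, that $\sum m_jk_j<\infty$, and that $\rho$ is finite; compare \cite{KT1}. For a Borel set $Y\subset\overline\HH$ put
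\begin{equation}\label{aY}
a_Y=\prod_{\zeta_j\in Y}b_j^{m_j}\;\exp\Big(\frac i\pi\int_{Y\cap\R}\frac{d\rho(s)}{s-\zeta}\Big),\qquad b_j=\frac{\zeta-\zeta_j}{\zeta-\bar\zeta_j}.
\end{equation}
Then $a=a_Y$ for $Y=\overline\HH$, and dominated convergence gives
\begin{equation}\label{mass}
\lim_{y\to\infty}y(1-a_Y(iy))=\mathcal M(Y):=2\sum_{\zeta_j\in Y}m_jk_j+\frac1\pi\rho(Y\cap\R).
\end{equation}

Near $\zeta_j$, complete the columns of $W(0,0)$ to a basis by a constant vector. The coefficient of this vector in $p(0,0)$ is divisible by $a$. So there is a vector polynomial $\gamma_j(\zeta)$ of degree less than $m_j$, with $\gamma_j(\zeta_j)\ne0$, such that
\begin{equation}\label{norming}
p=e^{i\theta}W\gamma_j+O\big((\zeta-\zeta_j)^{m_j}\big)
\end{equation}
at $(t,x)=(0,0)$. By \eqref{G}, this relation holds at all $(t,x)$. Letting $x\to-\infty$ gives $A(\zeta_j)\gamma_j(\zeta_j)=0$.

When $N\ge2$ we also need factors of $A$. Call an $N\times N$ Schur function $D$ a \emph{right divisor} of $A$ if $AD^{-1}$ is Schur and $D(i\infty)=I$. Suppose $A=A_1D_1=A_2D_2$ for two right divisors with the same determinant $\delta$, where $|\delta|\in\{1,|a|\}$ almost everywhere on $\R$. At almost every real point, either both $D_i$ or both $A_i$ are unitary. So $Z=D_1D_2^{-1}=A_1^{-1}A_2$ has unitary boundary values.

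Let $B=\adj D_2$, and let $\beta$ be a column of $\adj A=B\adj A_2$. By Jacobi's identity, the $2\times2$ minors of $B$ are divisible by $\delta$. Hence $\beta_iB_{mn}\equiv\beta_mB_{in}$ modulo $\delta H^\infty$. Also $D_1\beta\equiv0$, because $D_1\adj A=\delta\adj A_1$. Therefore $\beta_iD_1B\equiv0$, which says that $\beta_iZ$ is bounded. Since $\adj A$ is primitive, $Z$ is Schur by (F2), and then $Z=I$ by (F4).

\begin{prop}\label{prop:divisor}
If $|\delta|\in\{1,|a|\}$ almost everywhere on $\R$, then $A$ has at most one right divisor with determinant $\delta$.
\end{prop}

We denote this divisor by $A[\delta]$. For $N=1$ it is $\delta$ itself. Its existence, in the cases we need, will follow from section~\ref{asymptotics}.

\subsection{Solitons and bound states}

We use the dressing construction of \cite{ZS2}. Take finitely or countably many distinct points $\zeta_j\in\HH$ with $\sum k_j<\infty$, and vectors $h_j\in\C^N$. Put $\psi_j=(1,-h_j)^T$ and $\Theta_0=I$. Let $\pi_j$ be the orthogonal projector onto $\Theta_{j-1}(\zeta_j)\psi_j$, and define
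\begin{equation}\label{dress}
\Theta_j=(I-\pi_j+b_j\pi_j)\Theta_{j-1},\qquad \mathcal S[h]=-2\sum_jk_j(\pi_j)_{21},
\end{equation}
where the subscript $21$ denotes the lower left $N\times1$ block.

The $j$th term of $\mathcal S[h]$ has norm at most $k_j$, so $\mathcal S$ is continuous under termwise convergence of the $h_j$. If all $h_j\to0$, or all $|h_j|\to\infty$, then by induction every limit point of every $\pi_j$ is block diagonal. In that case $\mathcal S[h]\to0$.

Suppose $\Theta$ is a Schur function with $\Theta(i\infty)=I$, $\det\Theta=\prod b_j$ and $\Theta(\zeta_j)\psi_j=0$. Inductively, $\Theta\Theta_{j-1}^{-1}$ annihilates $\pi_j$ at $\zeta_j$, so $\Theta\Theta_j^{-1}$ is Schur. Since $1-|b_j(iy)|^2\le4k_j/y$, (F4) gives $\|\Theta\Theta_M^{-1}(iy)-I\|\le2y^{-1}\sum_{j>M}k_j$. Letting first $y\to\infty$ and then $M\to\infty$ yields the next result.

\begin{prop}\label{prop:dress}
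If $\Theta$ is a Schur function with $\Theta(i\infty)=I$, $\det\Theta=\prod b_j$ and $\Theta(\zeta_j)(1,-h_j)^T=0$ for all $j$, then $\lim_{y\to\infty}y\,\Theta_{21}(iy)=\mathcal S[h]$.
\end{prop}

For finitely many points, \eqref{dress} has the familiar closed form
\[
\mathcal S[h]=-i\sum_{m,n}h_m(M^{-1})_{mn},\qquad M_{mn}=\frac{\psi_m^*\psi_n}{\zeta_n-\bar\zeta_m}.
\]
With $h_j=g_je^{i\theta(\zeta_j)}$ and constant $g_j$, this is the multi-soliton solution of \eqref{veq}. We call it a \emph{bound state} when the speeds $c_j$ are all equal.

One point gives $\mathcal S=2kh/(1+|h|^2)$. For $N=1$ and $h=ge^{i\theta}$, this is the Hirota soliton \eqref{oscil} with
\begin{equation}\label{hsol}
U=\frac{k}{2\cosh k\xi},\qquad kx_0+i\varphi=\log g .
\end{equation}

For $N=2$, take the points $\zeta$ and $-\bar\zeta$, where $\kappa\neq0$, with vectors $(h,0)^T$ and $(0,\bar h)^T$. The first component of $\mathcal S$ is then
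\[
\frac{2kh\,(|h|^2+\kappa/\bar\zeta)}{|h|^4+2|h|^2+\kappa^2/|\zeta|^2}.
\]
For $h=ge^{i\theta}$ and $\lambda=\arg(\kappa\zeta)$, this is the Sasa-Satsuma soliton \eqref{oscil} with
\begin{equation}\label{sssol}
U=\frac{k|2\kappa\zeta|^{1/2}\cosh(k\xi+i\lambda/2)}{|\kappa|\cosh2k\xi+|\zeta|},\qquad kx_0+i\varphi=\log g+\tfrac12\ln|\zeta/\kappa|+\tfrac i2\lambda .
\end{equation}
These are the two envelopes used in \cite{AMW}.

\section{Asymptotic analysis}\label{asymptotics}

Let $q$ be a finite-energy solution and fix a sign $\epsilon=\pm$. Consider any sequence of observation points $(t_n,x_n)$ with $t_n\to\epsilon\infty$, and mark values at these points by a subscript $n$. After passing to a subsequence, we have $x_n/t_n\to v\in[-\infty,\infty]$. By Montel's theorem we may also assume that $P_n\to P_\infty=(p_\infty,W_\infty)$ locally uniformly in $\HH$. Note that $\det P_\infty=a$.

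Split $\overline\HH$ into the sets
\[
L=\{\epsilon(v-c(\zeta))>0\},\qquad R=\{\epsilon(v-c(\zeta))<0\},\qquad \Gamma=\{c(\zeta)=v\}.
\]
They correspond to waves far to the left of the observer, far to the right, and moving at the observer's speed. The set $\Gamma$ contains at most two real points, so $a_\Gamma$ is inner.

\subsection{Moving-coordinate limit of the Jost solutions}

Use the base point $(0,x_0)$ in \eqref{G}. Then
\begin{equation}\label{key}
a\,e^{i\vartheta_n}G_n=p_n\tilde p_0+e^{i\vartheta_n}W_n\tilde W_0 .
\end{equation}
On a compact subset of $L$ we have $x_n-x_0-c(\zeta)t_n\to+\infty$ uniformly. So $|e^{i\vartheta_n}|\le1$ there for large $n$, and $e^{i\vartheta_n}\to0$ locally uniformly in $L\cap\HH$. Thus the analytic functions $e^{i\vartheta_n}G_n$ converge in $L\cap\HH$ to $p_\infty\tilde p_0/a$, which is therefore analytic there.

On any half-disc whose closure lies in $L$, (F5) applies to $e^{i\vartheta_n}G_n$ with $f=a$ and $M=2$. It gives
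\[
\ln\|p_\infty\tilde p_0/a\|\le C\Im\zeta
\]
on the smaller half-disc, with $C$ independent of $x_0$. Let $x_0\to+\infty$, so that $\tilde p_0\to(1,0,\dots,0)$. We find that $p_\infty/a$ is analytic in $L\cap\HH$, with $\limsup|p_\infty/a|\le1$ at the real points of $L$.

On $R$ we argue in the same way, starting from
\[
a\,e^{-i\vartheta_n}G_n^{-1}=p_0\tilde p_n+e^{-i\vartheta_n}W_0\tilde W_n
\]
and letting $x_0\to-\infty$. By (F1), the two conclusions give
\begin{equation}\label{major}
|p_\infty|\le|a_L|,\qquad |\tilde p_\infty|\le|a_R|\qquad\text{throughout }\HH .
\end{equation}

Now factor $p_\infty=\phi\,\delta_L$ and $W_\infty=\Phi D$ by (F3). Put $\Theta=(\phi,\Phi)$ and $\delta_R=\det D$. Then $\tilde p_\infty=\tilde\phi\,\delta_R$, where $\tilde\phi$ is the first row of $\adj\Theta$. Both $\phi$ and $\tilde\phi$ are primitive, with boundary values of norm $1$.

We have $a=\delta_L\delta_R\det\Theta$, and all three factors are Schur. Hence $|\delta_L|\geq|a|$ and $|\delta_R|\ge|a|$, and (F4) allows us to normalize $\delta_L(i\infty)=1$ and $D(i\infty)=I$. Then $\Theta(i\infty)=I$ by \eqref{large}.

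By \eqref{major} and (F2), the quotients $\delta_L/a_L$ and $\delta_R/a_R$ are Schur. They satisfy
\begin{equation}\label{three}
(\delta_L/a_L)(\delta_R/a_R)\det\Theta=a_\Gamma ,
\end{equation}
so each of the three factors is inner. On $\R$ the matrix $\Theta$ has unit columns and unimodular determinant, so it is unitary by Hadamard's inequality. Thus $\Theta$ is Schur. Lastly, \eqref{mono} gives $|A\e|\le|W_\infty\e|\le|D\e|$, so $D$ is a right divisor of $A$.

\begin{lem}\label{lem:factor}
Every limit has the form $P_\infty=\Theta\diag(\delta_L,A[\delta_R])$, where $\Theta$ is Schur, $\Theta(i\infty)=I$, and the three factors in \eqref{three} are inner.
\end{lem}

\subsection{Real points with the observer's speed}

We next show that $\det\Theta$ has no singular factor. By \eqref{three}, such a factor could only come from a real point $s\in\Gamma$ with $\mu=\rho(\{s\})/\pi>0$.

Use the variable $w=1/(s-\zeta)\in\HH$, in which $a_{\{s\}}=e^{i\mu w}$. For a bounded analytic function $f\not\equiv0$, let $\ord_sf$ be the largest $\beta$ for which $e^{-i\beta w}f$ is bounded. For scalar $f$, the canonical factorization gives
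\[
\ord_sf=\rho_f(\{s\})/\pi=-\limsup_{y\to\infty}y^{-1}\ln|f|_{w=iy},
\]
and the order is additive on products. The order of a matrix is the least order of its entries.

Take the base point $(0,0)$. Choose a linear functional $\ell$ on matrices that preserves the orders of both $p_\infty\tilde p_0$ and $W_\infty\tilde W_0$. This is possible because the functionals that raise either order form two proper subspaces. Put
\[
f_n=\ell(p_n\tilde p_0),\qquad g_n=\ell(W_n\tilde W_0),\qquad r_n=f_n+e^{i\theta_n}g_n .
\]

The region $\Im w>1/2$ is a bounded disc in the $\zeta$-plane. So \eqref{key} and Proposition~\ref{prop:jost} show that, for each fixed $n$, the function $r_n$ is $O(e^{-\mu\Im w})$ there. By Cauchy's estimate, so is $r_n'=dr_n/dw$ in $\Im w\ge1$. Now consider the identity
\begin{equation}\label{wronsk}
f_n'g_n-f_ng_n'-i\theta_n'f_ng_n=r_n'g_n-r_ng_n'-i\theta_n'r_ng_n,\qquad \theta_n'=\frac{x_n+3\zeta^2t_n}{w^2}.
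\end{equation}
The right side is $O(e^{-\mu\Im w})$ in $\Im w\ge1$ for each $n$. The left side is at most $C|t_n|$ on the line $\Im w=1$, with $C$ independent of $n$, because $f_n$ and $g_n$ are uniformly bounded in $\HH$. By the maximum principle for bounded functions in a half-plane, the left side is at most $C|t_n|e^{-\mu(\Im w-1)}$ in $\Im w\ge1$.

Dividing by $t_n$ and letting $n\to\infty$, we obtain
\[
|(v+3\zeta^2)w^{-2}f_\infty g_\infty|\le Ce^{-\mu(\Im w-1)} .
\]
The prefactor is a non-zero rational function of $w$. Hence $\ord_sf_\infty+\ord_sg_\infty\ge\mu$.

It remains to identify these orders. Since $\tilde p_0$ and $\phi$ are primitive, $\ord_sf_\infty=\ord_s\delta_L$. The matrix $W_0\tilde W_0=aI-p_0\tilde p_0$ has order $0$, and hence so does $\tilde W_0$. For any $N\times N$ submatrix $W^\flat$ of $W_\infty$ we have $(\det W^\flat)\tilde W_0=(\adj W^\flat)W^\flat\tilde W_0$. This gives $\ord_sg_\infty\le\ord_s\tilde p_\infty=\ord_s\delta_R$. So $\delta_L\delta_R$ absorbs the whole factor $e^{i\mu w}$ of $a$.

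\begin{lem}\label{lem:atom}
In Lemma~\ref{lem:factor}, $\det\Theta$ is a Blaschke product whose zeros lie on $\Gamma$.
\end{lem}

\subsection{Eigenvalues with the observer's speed}

With each eigenvalue $\zeta_j$ we associate $m_j$ \emph{waves} $(j,l)$, where $0\le l<m_j$. Put $r=m_j-1-l$ and
\begin{gather}
X_{jl}(t)=c_jt+\frac{l-r}{k_j}\ln|t|,\qquad \omega_j=i(c_j+3\zeta_j^2)=-2k_j(3\kappa_j+ik_j)\ne0,\label{paths}\\
E_{jl}(t,x)=(-1)^r\,\frac{r!}{l!}\,(\omega_jt)^{l-r}e^{i\theta(\zeta_j)} .\label{Ejl}
\end{gather}
Then $|E_{jl}|$ is a constant multiple of $\exp(-k_j(x-X_{jl}(t)))$.

Pass to a diagonal subsequence along which every $x_n-X_{jl}(t_n)$ converges in $[-\infty,\infty]$, and along which $E_{jl}(t_n,x_n)$ converges whenever that limit is finite. For given $j$, let $l_j$ and $r_j$ be the numbers of waves for which the limit is $+\infty$ and $-\infty$ respectively. Since $X_{j,l+1}-X_{jl}\to+\infty$, these are the waves with $l<l_j$ and with $r<r_j$, and $l_j+r_j$ is either $m_j$ or $m_j-1$.

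We claim that $\delta_L$ and $\delta_R$ vanish at $\zeta_j$ to the exact orders $l_j$ and $r_j$. For $\zeta_j\notin\Gamma$ this follows from \eqref{three}. So let $\zeta_j\in\Gamma$. Write $m=m_j$ and $z=\zeta-\zeta_j$, and let $[f]_i$ denote the coefficient of $z^i$ in $f$.

Put $\tau_n=i(x_n+3\zeta_j^2t_n)$, so that $\tau_n/t_n\to\omega_j$. Then
\[
e^{i\theta_n(\zeta)}=e^{i\theta_n(\zeta_j)}F_n(\tau_nz),\qquad F_n(w)=\exp\big(w+O(t_n^{-1})w^2+O(t_n^{-2})w^3\big).
\]
For $l+r=m-1$, the Pad\'e approximant of $e^w$ of type $[l/r]$ is given by \cite{BG}
\[
\alpha(w)=\sum_{i=0}^r\binom ri(m-1-i)!\,(-w)^i,\qquad \beta(w)=\sum_{i=0}^l\binom li(m-1-i)!\,w^i ,
\]
with $\alpha e^w=\beta+O(w^m)$. The linear system that determines it is non-singular. So for large $n$ there are polynomials $\alpha_n\to\alpha$ and $\beta_n\to\beta$, of degrees $r$ and $l$, with $\alpha_nF_n=\beta_n+O(w^m)$. Multiplying \eqref{norming} by $\alpha_n(\tau_nz)$ gives
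\[
\alpha_n(\tau_nz)\,p_n=e^{i\theta_n(\zeta_j)}\beta_n(\tau_nz)\,W_n\gamma_j+O(z^m).
\]

Compare the coefficients of $z^{m-1}$. The Taylor coefficients of $p_n$ and $W_n\gamma_j$ are bounded uniformly in $n$. So only the highest power of $\tau_n$ matters on each side. The leading coefficients of $\alpha$ and $\beta$ are $(-1)^rl!$ and $r!$, and we find
\begin{equation}\label{pade}
[p_\infty]_l+o(1)=E_{jl}(t_n,x_n)\big([W_\infty\gamma_j]_r+o(1)\big),\qquad l+r=m-1 .
\end{equation}

For $l<l_j$ we have $E_{jl}\to0$, so $[p_\infty]_l=0$. For $r<r_j$ we have $|E_{jl}|\to\infty$, so $[W_\infty\gamma_j]_r=0$. Now $\phi(\zeta_j)\ne0$ and $\Phi(\zeta_j)$ has rank $N$. Therefore $\delta_L=O(z^{l_j})$ and $D\gamma_j=O(z^{r_j})$. Since $\delta_R\gamma_j=(\adj D)D\gamma_j$, also $\delta_R=O(z^{r_j})$.

If $l_j+r_j=m$, these orders are exact and $\det\Theta(\zeta_j)\ne0$.

If $l_j+r_j=m-1$, put $l=l_j$ and $r=r_j$. Then $E_{jl}$ has a finite non-zero limit $E$, and \eqref{pade} becomes
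\[
\phi(\zeta_j)[\delta_L]_l=E\,\Phi(\zeta_j)[D\gamma_j]_r .
\]
If both sides were zero, $\delta_L\delta_R$ would vanish to order at least $m+1$, which is impossible. So both are non-zero, and
\begin{equation}\label{kernel}
\Theta(\zeta_j)(1,-Eg)^T=0,\qquad g=[D\gamma_j]_r/[\delta_L]_l\ne0 .
\end{equation}
Counting orders in $a=\delta_L\delta_R\det\Theta$, we see that $\delta_R$ has order exactly $r$ and that $\det\Theta$ has a simple zero. This proves the claim.

Define a \emph{cluster} $\alpha$ to be a maximal set of waves with a common path $X_\alpha(t)=c_\alpha t+\sigma_\alpha\ln|t|$. It contains at most one wave for each $j$. The waves for which $x_n-X_{jl}(t_n)$ stays bounded form a single cluster, unless there are none.

In the first case, $l_j$ and $r_j$ depend only on $\alpha$ and $\epsilon$. They count the waves $(j,l)$ for which $X_{jl}-X_\alpha$ tends to $-\infty$ and to $+\infty$, respectively, as $t\to\epsilon\infty$. By Lemmas~\ref{lem:factor} and~\ref{lem:atom},
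\begin{equation}\label{deltas}
\delta_L=\prod_jb_j^{l_j}\exp\Big(\frac i\pi\int\frac{\chi\,d\rho}{s-\zeta}\Big),\qquad
\delta_R=\prod_jb_j^{r_j}\exp\Big(\frac i\pi\int\frac{(1-\chi)\,d\rho}{s-\zeta}\Big).
\end{equation}
Here $\chi(s)=1$ where $\epsilon(c_\alpha+3s^2)>0$, and $\chi(s)=0$ where $\epsilon(c_\alpha+3s^2)<0$. At the remaining points, of which there are at most two, $\chi(s)\in[0,1]$ and
\begin{equation}\label{chi}
\chi(s)\rho(\{s\})=\pi\ord_sp_\infty .
\end{equation}
We call $\alpha$ \emph{resonant} if $\rho$ has a point mass at one of these points. For a non-resonant cluster, the values of $\chi$ there play no role.

For $(j,l)\in\alpha$ define
\begin{equation}\label{cluster}
g_{jl}^\epsilon=\lim_{\zeta\to\zeta_j}(\zeta-\zeta_j)^{l-r}\,\frac{A[\delta_R](\zeta)\,\gamma_j(\zeta)}{\delta_L(\zeta)},\qquad
q_\alpha^\epsilon(t,x;\chi)=\mathcal S\big[(E_{jl}(t,x)\,g_{jl}^\epsilon)_{(j,l)\in\alpha}\big].
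\end{equation}
By \eqref{large} and $(p_\infty)_2=\Theta_{21}\delta_L$, the limit of $q(t_n,x_n)$ equals $\lim_{y\to\infty}y\Theta_{21}(iy)$. Proposition~\ref{prop:dress} and \eqref{kernel} evaluate this limit, which establishes the following.

\begin{lem}\label{lem:limit}
Every sequence $(t_n,x_n)$ with $t_n\to\epsilon\infty$ has a subsequence along which one of two alternatives holds.

{\rm(i)} $|x_n-X_\alpha(t_n)|\to\infty$ for every cluster $\alpha$, and $q(t_n,x_n)\to0$.

{\rm(ii)} $x_n-X_\alpha(t_n)$ is bounded for exactly one cluster $\alpha$, and $q(t_n,x_n)-q_\alpha^\epsilon(t_n,x_n;\chi)\to0$, with $\chi$ given by \eqref{chi}.
\end{lem}

\subsection{Asymptotic expansion for large time}

We now remove the subsequences. Call $\chi$ \emph{admissible} for $\alpha$ if it arises in Lemma~\ref{lem:limit} from some sequence with $x_n=X_\alpha(t_n)$. Admissible functions exist, and for each of them the divisor $A[\delta_R]$ exists.

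Each $|g_{jl}^\epsilon|$ is bounded above and away from zero, uniformly over admissible $\chi$. This follows from \eqref{deltas}, Cauchy's estimate for $D\gamma_j$, and the inequality $|D\gamma_j|\ge|\delta_R||\gamma_j|$. The properties of $\mathcal S$ listed after \eqref{dress} then give
\begin{equation}\label{tails}
|q_\alpha^\epsilon|\le\sum_{(j,l)\in\alpha}k_j,\qquad q_\alpha^\epsilon(t,x;\chi)\to0\quad\text{as }|x-X_\alpha(t)|\to\infty,
\end{equation}
uniformly in $t$ and $\chi$.

Next put
\[
e_\alpha(t,\chi)=\sup_{z\in\R}\frac{|q-q_\alpha^\epsilon(\cdot\,;\chi)|(t,X_\alpha(t)+z)}{1+|z|}.
\]
Given $t_n\to\epsilon\infty$, choose a subsequence along which $P(t_n,X_\alpha(t_n))$ converges, and let $\chi$ be the associated admissible function. Let $z_n$ be any bounded sequence. By the last inequality in \eqref{mono}, every limit of $p(t_n,X_\alpha(t_n)+z_n)$ has the same orders $\ord_s$ as the limit at $z=0$. So Lemma~\ref{lem:limit} holds at these points with the same $\chi$. As $q$ and $q_\alpha^\epsilon$ are bounded, it follows that $e_\alpha(t_n,\chi)\to0$.

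Hence $\inf_\chi e_\alpha(t,\chi)\to0$ as $t\to\epsilon\infty$. Choose an admissible $\chi_\alpha(t)$ that attains this infimum to within $1/|t|$, and write $q_\alpha^\epsilon(t,x)=q_\alpha^\epsilon(t,x;\chi_\alpha(t))$. For a non-resonant cluster no choice is involved.

Finally, take any sequence $(t_n,x_n)$ with $t_n\to\epsilon\infty$, and a subsequence as in Lemma~\ref{lem:limit}. In case (i), $q$ and every $q_\alpha^\epsilon$ tend to zero. In case (ii), $q-q_\alpha^\epsilon\to0$ and every other $q_\beta^\epsilon$ tends to zero. By \eqref{tails} and $\sum m_jk_j<\infty$, dominated convergence gives $q-\sum_\alpha q_\alpha^\epsilon\to0$ along the subsequence in both cases. We have proved the main result.

\begin{thm}\label{thm:res}
Let $q$ be any finite-energy solution of \eqref{veq}, in particular of the Hirota equation \eqref{heq} or the Sasa-Satsuma equation \eqref{sseq}. Then
\begin{equation}
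\lim_{t\to\pm\infty}\ \sup_{x\in\R}\Big|q(t,x)-\sum_\alpha q_\alpha^\pm(t,x)\Big|=0 .
\end{equation}
The sum runs over the clusters of the paths \eqref{paths}, and it converges uniformly, with
\[
\sum_\alpha\sup|q_\alpha^\pm|\le\sum_jm_jk_j\le\tfrac12\|q\|_{L^2}^2 .
\]
Each term is given by \eqref{Ejl}, \eqref{deltas} and \eqref{cluster}. For a non-resonant cluster, the vectors $g_{jl}^\pm$ are non-zero constants determined by the initial data. For a resonant cluster, they may depend on $t$ through the values $\chi_\alpha(t)\in[0,1]$ at one or two points, and each stays in a compact subset of $\C^N\setminus\{0\}$.
\end{thm}

Clusters with $c_\alpha>0$ are never resonant. No cluster is resonant if $|a|$ is bounded below near $\R$, or if $a$ continues analytically across $\R$.

If $\zeta_j$ is an eigenvalue, then $\Psi=e^{-i\zeta_jx/2}p(\zeta_j)$ decays exponentially as $x\to\pm\infty$, by \eqref{norming}. It satisfies $\partial_x(\Psi^*\Sigma\Psi)=k_j|\Psi|^2+2\Re(\Psi^*\Sigma Q\Psi)$. Integrating gives $\|q(t)\|_{L^\infty}\ge k_j/2$ for all $t$. With Theorem~\ref{thm:res}, this yields an exact criterion for decay.

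\begin{cor}\label{cor:decay}
A finite-energy solution satisfies $\|q(t)\|_{L^\infty}\to0$ as $t\to+\infty$, or equivalently as $t\to-\infty$, if and only if $a$ has no zeros in $\HH$.
\end{cor}

\section{Constants of motion}\label{com}

For both equations \eqref{heq} and \eqref{sseq}, the momentum $\mathcal P=\int|u|^2dx$ equals $\frac14\int|q|^2dx$. Letting $x\to+\infty$ in \eqref{large} and using \eqref{mass} gives the trace formula $\int|q|^2dx=\mathcal M(\overline\HH)$.

The analysis above also locates this momentum. Let $v$ be a speed with $\mathcal M(\{c=v\})=0$, which excludes only countably many values, and take $x_n=vt_n$. Then $a_\Gamma=1$. So Lemma~\ref{lem:factor} and (F4) give $\Theta=I$ and $(p_\infty)_1=a_L$ for every limit. The last estimate in \eqref{large}, combined with \eqref{mass}, gives the following result.

\begin{thm}\label{thm:mom}
A finite-energy solution of the Hirota or Sasa-Satsuma equation has momentum
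\[
\mathcal P=\frac12\sum_jm_jk_j+\frac1{4\pi}\rho(\R).
\]
If $\mathcal M(\{c=v\})=0$, then
\[
\lim_{t\to+\infty}\int_{-\infty}^{vt}|u|^2dx=\lim_{t\to-\infty}\int_{vt}^{\infty}|u|^2dx
=\frac12\sum_{c_j<v}m_jk_j+\frac1{4\pi}\rho(\{s:-3s^2<v\}).
\]
\end{thm}

So $\rho/4\pi$ is the momentum distribution of the radiation. All of it, including any singular part, travels at the group velocity.

\section{Position shifts and phase shifts}\label{shifts}

Fix an eigenvalue $\zeta_j$, and assume throughout this section that $\rho$ has no point mass where $-3s^2=c_j$. Let $a_>$ and $a_<$ be the factors \eqref{aY} for the sets $\{c>c_j\}$ and $\{c<c_j\}$. Then $(a_L,a_R)=(a_<,a_>)$ in the asymptotic future, and $(a_L,a_R)=(a_>,a_<)$ in the asymptotic past.

\subsection{The Hirota equation}

Suppose $\zeta_j$ is the only eigenvalue with speed $c_j$. Then each wave $(j,l)$ is a cluster by itself, with $\delta_L=b_j^la_L$ and $\delta_R=b_j^ra_R$. Since $b_j'(\zeta_j)=1/(2ik_j)$, formula \eqref{cluster} gives
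\begin{equation}
E_{jl}\,g_{jl}^\pm=(-1)^r\frac{r!}{l!}\big(4k_j^2(k_j-3i\kappa_j)t\big)^{l-r}\gamma_j(\zeta_j)\Big(\frac{a_>(\zeta_j)}{a_<(\zeta_j)}\Big)^{\pm1}e^{i\theta(\zeta_j)} .
\end{equation}
The position and the envelope phase can be read off from \eqref{hsol}. The factor $t^{l-r}$ contributes the sign $(-1)^{m_j-1}$ when $t<0$. Inserting \eqref{aY}, we obtain the shifts.

\begin{thm}\label{thm:hshift}
Let $u$ be a finite-energy solution of the Hirota equation. Let $\zeta_j$ be the only eigenvalue with speed $c_j$, and let $\rho$ have no point mass where $-3s^2=c_j$. As $t\to\pm\infty$, this eigenvalue contributes $m_j$ solitons \eqref{oscil}, \eqref{hsol} with parameter $\zeta_j$. They are centered at
\[
x=X_{jl}(t)+\frac1{k_j}\ln\Big(\frac{r!}{l!}\,\big|4k_j^2(k_j-3i\kappa_j)\big|^{l-r}|\gamma_j(\zeta_j)|\Big)\pm\frac12\Delta x_j,\qquad l+r=m_j-1 .
\]
The shifts in position and envelope phase do not depend on $l$. They are
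\begin{align}
\Delta x_j&=\frac1{k_j}\sum_{i\ne j}m_i\sgn(c_j-c_i)\ln\frac{(k_j+k_i)^2+(\kappa_j-\kappa_i)^2}{(k_j-k_i)^2+(\kappa_j-\kappa_i)^2}
+\frac2\pi\int\frac{\sgn(c_j+3s^2)}{|s-\zeta_j|^2}\,d\rho(s),\label{hdx}\\
\Delta\varphi_j&=\pi(m_j-1)+2\sum_{i\ne j}m_i\sgn(c_j-c_i)\arg\frac{\zeta_j-\bar\zeta_i}{\zeta_j-\zeta_i}\nonumber\\
&\qquad-\frac2\pi\int\frac{\sgn(c_j+3s^2)\,(s-\kappa_j)}{|s-\zeta_j|^2}\,d\rho(s)\pmod{2\pi}.\label{hdphi}
\end{align}
The sums and integrals converge absolutely.
\end{thm}

\subsection{The Sasa-Satsuma equation}

Here $\bar q=Jq$, where $J$ exchanges the two components. It follows that $\overline{P(-\bar\zeta)}=\diag(1,J)P(\zeta)\diag(1,J)$. So the eigenvalues are symmetric under $\zeta\mapsto-\bar\zeta$, and an eigenvalue with $\kappa_j\ne0$ always shares its speed with its mirror image.

Suppose all eigenvalues with speed $c_j$ are simple. They then form one cluster, with $\delta_L=a_L$ and $\delta_R=a_R$. Formula \eqref{cluster} gives
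\begin{equation}\label{gpm}
g_j^+=\frac{A[a_>]\gamma_j}{a_<}\bigg|_{\zeta_j},\qquad g_j^-=\frac{A[a_<]\gamma_j}{a_>}\bigg|_{\zeta_j}.
\end{equation}

These vectors simplify for pure collisions of oscillatory solitons. By this we mean that $\rho=0$, that the eigenvalues are simple and form pairs $\zeta_i,-\bar\zeta_i$ with $\kappa_i\neq0$ and distinct speeds $c_i$, and that each $\gamma_i$ is a multiple of $(1,0)^T$. The mirror point then has the vector $J\bar\gamma_i$. Put $\check b_i=(\zeta+\bar\zeta_i)/(\zeta+\zeta_i)$. Since $A(\zeta_i)\gamma_i=0$, the first column of $A$ is divisible by $\prod b_i$. Likewise the second is divisible by $\prod\check b_i$. By (F4), $A=\diag(\prod b_i,\prod\check b_i)$. By Proposition~\ref{prop:divisor}, $A[a_>]$ and $A[a_<]$ are the corresponding partial products. So $g_j^\pm$ are multiples of $(1,0)^T$, and \eqref{sssol} applies.

\begin{thm}\label{thm:ssshift}
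Let $u$ be a finite-energy solution of the Sasa-Satsuma equation. Let all eigenvalues with speed $c_j$ be simple, and let $\rho$ have no point mass where $-3s^2=c_j$. As $t\to\pm\infty$, these eigenvalues contribute the bound state with the vectors \eqref{gpm}, which are related by
\begin{equation}\label{polar}
g_j^+=\frac{a_>(\zeta_j)}{a_<(\zeta_j)}\,A[a_>](\zeta_j)\,A[a_<](\zeta_j)^{-1}\,g_j^- .
\end{equation}
In a pure collision of finitely or infinitely many oscillatory solitons, each wave emerges as an oscillatory soliton \eqref{oscil}, \eqref{sssol} with the same $\zeta_j$, and
\begin{equation}\label{ssdx}
k_j\Delta x_j+i\Delta\varphi_j=\sum_{i\ne j}\sgn(c_j-c_i)\log\bigg(\Big(\frac{\zeta_j-\bar\zeta_i}{\zeta_j-\zeta_i}\Big)^2\frac{\zeta_j+\zeta_i}{\zeta_j+\bar\zeta_i}\bigg)\pmod{2\pi i}.
\end{equation}
\end{thm}

The derivation of \eqref{polar} did not use the symmetry $J$, so that formula holds for \eqref{veq} with any $N$.

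\subsection{Two-soliton collisions and the center of momentum}

For two solitons and $\rho=0$, formulas \eqref{hdx} and \eqref{ssdx} give the position shifts in Theorems~3 and~4 of \cite{AMW}. The phase shifts agree with those derived in section~3 of that paper. In its notation these are $2\gamma_2$ and $-2\gamma_1$ for the Hirota equation, and $2\gamma_2+\delta_2$ and $-2\gamma_1-\delta_1$ for the Sasa-Satsuma equation. (The phase formulas displayed in its Theorems~3 and~4 differ from these values in some signs, apparently by misprint.)

The pair terms in $m_jk_j\Delta x_j$ are antisymmetric in $i$ and $j$, so they cancel in a sum over $j$. This has the following consequence.

\begin{cor}\label{cor:com}
Let a finite-energy solution of the Hirota equation have a finite, non-zero number of eigenvalues, each satisfying the hypotheses of Theorem~\ref{thm:hshift}. Then
\begin{equation}
\sum_jm_jk_j\Delta x_j=\frac2\pi\sum_jm_jk_j\int\frac{\sgn(c_j+3s^2)}{|s-\zeta_j|^2}\,d\rho(s).
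\end{equation}
If all $c_j>0$, the left side is non-negative, and it vanishes if and only if $\rho=0$.
\end{cor}

Thus, for right-moving solitons, the balance law found in \cite{AMW} holds precisely when the solution has no radiation.

\section{Interaction features and concluding remarks}\label{remarks}

The results show several features that are absent from collisions of two oscillatory solitons.

(1) By \eqref{hdx}, a Hirota soliton is displaced to the right by every wave with a smaller signed speed and to the left by every wave with a larger one. This holds for radiation as well as for solitons. The total displacement is finite even when the soliton meets infinitely many others.

(2) An eigenvalue of multiplicity $m$ always splits into $m$ waves, with gaps $(2/k)\ln|t|+O(1)$. Neither radiation nor other solitons can change this rate.

(3) Waves from different eigenvalues stay bound exactly when both $c_j$ and $(l-r)/k_j$ agree. So bound states can also travel on logarithmically curved paths.

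(4) For the Sasa-Satsuma equation, the matrix in \eqref{polar} need not be diagonal. An incoming oscillatory soliton leaves as a breather whenever both components of $g_j^+$ are non-zero.

The proof of Theorem~\ref{thm:res} used the equation only through the Cauchy theory in $H^1$, the anti-Hermitian polynomial matrix $V$, the finiteness of $\Gamma\cap\R$, and the inequality $\omega_j\ne0$. All of these are available for the focusing NLS equation and its vector version
\[
iq_t+q_{xx}+2|q|^2q=0,
\]
for which
\[
V=i\zeta^2\Pi-\zeta Q-i\Sigma(Q_x-Q^2),\qquad \theta=\zeta x-\zeta^2t,\qquad c(\zeta)=2\kappa,\qquad \omega_j=2k_j .
\]
In section~\ref{asymptotics} one replaces $x_n+3\zeta^2t_n$ by $x_n-2\zeta t_n$, $v+3\zeta^2$ by $v-2\zeta$, and $c_\alpha+3s^2$ by $c_\alpha-2s$. With these substitutions, Theorem~\ref{thm:res} and Corollary~\ref{cor:decay} hold for all $H^1$ data.

Two questions remain open. First, the argument is based on compactness. It gives no rate of convergence, and it describes the radiation only through Theorem~\ref{thm:mom}. Second, for a resonant cluster we have not shown that the fractions $\chi_\alpha(t)$ converge. They measure how a point mass of radiation is divided between the two sides of a soliton that moves at its group velocity, and they are the only parameters in Theorem~\ref{thm:res} that we have not computed from the initial data.

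\end{document}
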